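\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\allowdisplaybreaks[3]

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\matn{M_{n}(\C)}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}_R}
\def\Res{\mathcal{R}}
\def\loc{\mathrm{loc}}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Singular matrix potentials in 2D]{Reconstruction of singular matrix potentials and the $L\log L$ threshold for the Gel'fand-Calder\'on problem in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reconstruct a matrix-valued potential $v$ on a bounded Lipschitz planar domain from the Dirichlet-to-Neumann map of $-\Delta+v$. The only regularity assumption is that the energy form is bounded and satisfies a G\aa rding inequality on a Hilbert space embedded in $H^1$. This covers all potentials in $L\log L$ and all distributions in $H^{-s}$, $s<1$; for the latter we also prove logarithmic stability. Conversely, we show that uniqueness fails for real scalar potentials in $L^1$, and in every Orlicz space which is not contained in $L\log L$.
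\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^2$ be a bounded Lipschitz domain and let $v=(v_{ij})$ be an $n\times n$ matrix of complex distributions on $\R^2$ supported in $\bar D$ (potentials given as functions on $D$ are extended by zero). We consider the Dirichlet problem
\begin{equation}\label{equa}
-\Delta u+vu=0\ \text{ in }D,\qquad u|_{\partial D}=f,
\end{equation}
in variational form. For $u,w\in C_c^\infty(\R^2,\C^n)$ put
\[
V(u,w)=\sum_{i,j}\langle v_{ij},u_j\bar w_i\rangle,\qquad
\B(u,w)=\int_{\R^2}\nabla u\cdot\nabla\bar w\,dx+V(u,w),
\]
where $\langle\cdot,\cdot\rangle$ always denotes a bilinear pairing. We call $v$ \emph{admissible} if there is a Hilbert space $Q\subset H^1(\R^2,\C^n)$, with continuous inclusion and with $C_c^\infty$ as a dense subspace, such that
\begin{equation}\label{adm}
|\B(u,w)|\le C_0\|u\|_Q\|w\|_Q,\qquad \Ree\B(u,u)\ge c_0\|u\|_Q^2-C_0\|u\|_{L^2}^2
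\end{equation}
for some $c_0,C_0>0$. The forms $\B$ and $V$ then extend to $Q$. These are the usual hypotheses under which the Fredholm alternative holds for \eqref{equa}. They are satisfied, with $Q=H^1$, by every $v\in L\log L(D,\matn)$ and by every $v\in H^{-s}(\R^2,\matn)$, $s<1$, supported in $\bar D$. With a smaller $Q$, one may add any nonnegative Hermitian potential in $L^1$ (see section \ref{secadm}).

Let $Q_0$ be the space of functions in $Q$ which vanish outside $D$, and let $T\subset H^{1/2}(\partial D,\C^n)$ be the space of traces of functions in $Q$. We exclude zero from the Dirichlet spectrum:
\begin{equation}\label{direig}
\text{if }u\in Q_0\text{ and }\B(u,w)=0\text{ for all }w\in Q_0,\text{ then }u=0.
\end{equation}
Then each $f\in T$ is the trace of some $u_f\in Q$, unique in $D$, with $\B(u_f,w)=0$ for all $w\in Q_0$. The Dirichlet-to-Neumann map $\Phi$ is defined by
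\begin{equation}\label{defphi}
\langle\Phi f,\bar w|_{\partial D}\rangle=\int_D\nabla u_f\cdot\nabla\bar w\,dx+V(u_f,w),\qquad w\in Q.
\end{equation}
It acts on matrices column by column, and $\Phi_0$ denotes the map for $v=0$.
\smallskip

{\bf Problem 1.} Recover $v$ from $\Phi$.
\smallskip

This question goes back to Gel'fand \cite{G} and Calder\'on \cite{C}. For general differentiable scalar potentials in the plane it was solved by Bukhgeim \cite{B}, by means of solutions with quadratic phase. Novikov and Santacesaria \cite{NS} treated the multi-channel case $n\ge2$: their main theorem reconstructs potentials in $C^1(\bar D,\matn)$ vanishing on the boundary of a $C^2$ domain. Stability in this case was proved in \cite{S}, and uniqueness for systems on surfaces in \cite{AGTU}, again for differentiable potentials.

Lower regularity has been studied for $n=1$. Uniqueness in $L^p$ was obtained for $p>2$ in \cite{BIY} and for $p>4/3$ in \cite{BTW}. Recently C\^arstea and Wang \cite{CW} and Feizmohammadi \cite{Fe} independently reached all $p>1$. Reconstruction formulas were given for $v\in H^{1/2}$ in \cite{AFR}, for $v\in H^s$, $s>0$, in \cite{Te}, and locally for generic real potentials in $L^p$, $p>1$, in \cite{LV}. More is known when $v$ comes from a positive scalar conductivity (see \cite{Na}, \cite{AP}, \cite{NRT}), a structure which we do not assume.

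Here we solve Problem 1 for all admissible potentials and all $n$. We also show that the theorem of \cite{CW}, \cite{Fe} is false for $p=1$: the largest Orlicz space in which uniqueness holds is $L\log L$. As far as we know, both results are new even for $n=1$.
\smallskip

As in \cite{N}, \cite{Na}, \cite{NS}, we first find the boundary values of some special solutions from an integral equation on $\partial D$. We use Faddeev's solutions \cite{Fa} with linear phase. As in \cite{Fe}, only large frequencies occur, and $v$ is identified through the first coefficient of the expansion at infinite frequency. The new step is that this coefficient is computed inside $D$ by an orthogonal projection.

Write $z=x_1+ix_2$, $\xi=\xi_1+i\xi_2$, $\partial=\partial/\partial z$, $\bar\partial=\partial/\partial\bar z$, and fix an open disc $\Omega\supset\bar D$. For $k\in\C\setminus\{0\}$ let
\begin{gather}
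E_+(z,k)=e^{kz},\qquad E_-(z,k)=e^{\bar k\bar z},\nonumber\\
\label{defp}
p_k(\xi)=|\xi|^2-|k|^2-2i\Ree(k\xi)=(\bar\xi-ik)(\xi-i\bar k),\\
\label{defG}
g_k(z)=\frac1{4\pi^2}\int_{\R^2}\frac{e^{ix\cdot\xi}}{p_k(\xi)}\,d\xi,\qquad G_k(z)=e^{\Ree(kz)}g_k(z).
\end{gather}
Then $-\Delta G_k=\delta$. The matrix-valued Faddeev solutions $\psi_\pm(z,k)$ are defined by
\begin{equation}\label{defpsi}
\psi_\pm=E_\pm I-G_k*(v\psi_\pm),
\end{equation}
where $I$ is the identity matrix and the columns of $\psi_\pm$ belong locally to $Q$.

Let $\M$ denote the mean value in $k$ over the annulus $R<|k|<2R$. Let $\mathcal H_R$ be the Hilbert space of pairs $m=(m_+,m_-)$ of $\matn$-valued functions on this annulus, with $\|m\|^2=\M(|m_+|^2+|m_-|^2)$, where $|\cdot|$ is the Hilbert-Schmidt norm. For $z\in\C$ define $K_z:L^2(\partial D,\matn)\to\mathcal H_R$ by
\begin{equation}\label{defK}
(K_z\ell)_\pm(k)=E_\pm(z,k)^{-1}\int_{\partial D}\ell(\zeta)\psi_\pm(\zeta,k)\,|d\zeta|.
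\end{equation}
For $z\in D$ let $m^R(z,\cdot)$ be the orthogonal projection of the constant pair $(I,I)$ onto the closure of the range of $K_z$, that is,
\begin{equation}\label{defm}
m^R(z,\cdot)=\lim_{\alpha\to0+}K_z(\alpha+K_z^*K_z)^{-1}K_z^*(I,I).
\end{equation}
For $z\in\Omega\setminus\bar D$ put $m^R_\pm=E_\pm^{-1}\psi_\pm$. Thus $m^R$ involves only the values of $\psi_\pm$ on $\C\setminus D$.

\begin{theo}\label{theorec}
Let $D\subset\R^2$ be a bounded Lipschitz domain and let $v$ be an admissible matrix potential satisfying \eqref{direig}. There is $\rho\ge1$ such that, for $|k|\ge\rho$,
\begin{equation}\label{bord}
\psi_\pm=E_\pm I-G_k*\big((\Phi-\Phi_0)\psi_\pm\big)\quad\text{on }\partial D\text{ and in }\C\setminus\bar D,
\end{equation}
where $(\Phi-\Phi_0)\psi_\pm$ is regarded as a distribution supported on $\partial D$. The potential is given by
\begin{equation}\label{recv}
v=\lim_{R\to\infty}v_R\ \text{ in }\mathcal D'(\Omega),\qquad v_R=4\bar\partial\,\M\big(k\,m_+^R(z,k)\big).
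\end{equation}
More precisely, for $R\ge\rho$ and $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{estv}
|\langle v-v_R,\phi\rangle|\le C\omega(R)\|\phi\|_{C^2},
\end{equation}
where $\omega(R)$, defined in \eqref{defom}, tends to zero. If $v\in H^{-s}$ with $1/2<s<1$, then $\omega(R)\le CR^{-2(1-s)}$.
\end{theo}

The next proposition shows that the functions in Theorem \ref{theorec} exist and can be found from $\Phi$. By a solution of \eqref{bord} on $\partial D$ we mean a matrix $f$, with columns in $T$, such that $E_\pm I-G_k*((\Phi-\Phi_0)f)$ belongs to $H^1_\loc(\R^2)$ and has trace $f$. Membership in $H^1_\loc$ is automatic if $Q=H^1$.

\begin{prop}\label{propsolv}
Under the hypotheses of Theorem \ref{theorec}, for $|k|\ge\rho$, equation \eqref{defpsi} and equation \eqref{bord} on $\partial D$ each have exactly one solution. If $V$ is a compact form on $H^1$, in particular if $v\in L\log L$ or $v\in H^{-s}$, $s<1$, then \eqref{bord} is a Fredholm equation of the second kind in $H^{1/2}(\partial D)$.
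\end{prop}

\begin{rem}
The limit \eqref{recv} is a weak one, whereas the formula of \cite{NS} converges pointwise. If $v\in L^p$, $p>1$, then $v\in H^{-s}$ for some $s\in(1/2,1)$. Applying \eqref{estv} to a mollifier of width $R^{-(1-s)/3}$, one recovers $v$ at each of its Lebesgue points.
\end{rem}

We obtain the following uniqueness and stability statements.

\begin{cor}\label{coruni}
Let $v_1,v_2$ be admissible matrix potentials satisfying \eqref{direig}. If $\langle\Phi_1f,g\rangle=\langle\Phi_2f,g\rangle$ whenever $f,g$ are traces of smooth functions, then $v_1=v_2$.
\end{cor}

\begin{cor}\label{corstab}
Let $1/2<s<1$, and let $v_1,v_2$ be supported in $\bar D$ and satisfy \eqref{direig} and $\|v_j\|_{H^{-s}}\le N$. Put $d=\|\Phi_1-\Phi_2\|_{H^{1/2}\to H^{-1/2}}$. Then, for $\phi\in C_c^\infty(\Omega)$,
\[
|\langle v_1-v_2,\phi\rangle|\le C(D,\Omega,n,s,N)\big(\log(3+d^{-1})\big)^{-2(1-s)}\|\phi\|_{C^2}.
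\]
\end{cor}

Beyond $L\log L$ a potential can hide a whole disc. For $v\in L^1$ with compact support in $D$, call $u$ a \emph{distributional solution} of \eqref{equa} if $u,vu\in L^1(D)$, the equation holds in $\mathcal D'(D)$, and $u$ is of class $H^1$ near $\partial D$ with trace $f$. If there is exactly one such solution for each $f\in H^{1/2}(\partial D)$, its normal derivative defines $\Phi f$. For $v\in L\log L$ this agrees with \eqref{defphi}, since $u_f$ is a distributional solution.

\begin{theo}\label{theocex}
Let $n=1$, let $D_0$ be an open disc with $\bar D_0\subset D$, and let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Theta(0)=0$ and
\[
\liminf_{t\to\infty}\frac{\Theta(t)}{t\log t}=0.
\]
There is $v\le0$, compactly supported in $D$, with $\int_D(|v|+\Theta(|v|))\,dx<\infty$, having the following property. For all $q\in L^\infty(D_0)$ and $f\in H^{1/2}(\partial D)$, problem \eqref{equa} with potential $v+q$ has exactly one distributional solution $u$, and $u$ vanishes in $D_0$ and does not depend on $q$. In particular, all the potentials $v+q$ have the same Dirichlet-to-Neumann map.

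There is also a potential $v$ with this property which belongs to $L(\log L)^\alpha$ for every $0\le\alpha<1$, and for which all these solutions have finite energy: $u\in H^1(D)$ and $\int_D|v||u|^2dx<\infty$.
\end{theo}

\begin{rem}
Kenig and Nadirashvili \cite{KN} showed that unique continuation fails for $L^1$ potentials. In Theorem \ref{theocex} all solutions have to vanish on the same disc, while the Dirichlet problem remains uniquely solvable. Shielding by non-integrable potentials was found in \cite{GLU}. Our building blocks are narrow wells of the kind used to approximate point interactions \cite{AGHH}.
\end{rem}

\begin{rem}
Our results do not decide uniqueness for distributions $v$ whose form is bounded on $H^1$ but violates the second inequality in \eqref{adm}.
\end{rem}

Sections \ref{secadm} and \ref{secpre} deal with the direct problem and with the solutions $\psi_\pm$. The positive results are proved in section \ref{secpf}, and Theorem \ref{theocex} in section \ref{seccex}.

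\section{Admissible potentials}\label{secadm}

We first justify the examples given in the introduction.

\begin{lem}\label{lemex}
Let $v_1$ be supported in $\bar D$ and belong to $L\log L$ or to $H^{-s}$, $0\le s<1$. Then its form is compact on $H^1$, and $v_1$ is admissible with $Q=H^1$. In the second case $c_0,C_0$ depend only on $n$, $s$ and a bound for $\|v_1\|_{H^{-s}}$. If $v_2\in L^1(D,\matn)$ is Hermitian and nonnegative, then $v_1+v_2$ is admissible.
\end{lem}

\begin{proof}
By Trudinger's inequality \cite{Tr}, the product of two $H^1$ functions belongs to the Orlicz space $\exp L(D)$, which is dual to $L\log L(D)$. Hence
\[
|V(u,w)|\le C\|v_1\|_{L\log L}\|u\|_{H^1}\|w\|_{H^1}.
\]
Bounded functions are dense in $L\log L$ and give compact forms, so $V$ is compact. Therefore $|V(u,u)|\le\frac12\|u\|_{H^1}^2+C\|u\|_{L^2}^2$, which gives \eqref{adm}. For $v_1\in H^{-s}$ the same conclusions, with uniform constants, follow from interpolation and the Sobolev product estimate $\|uw\|_{H^s}\le C\|u\|_{H^\sigma}\|w\|_{H^\sigma}$, where $\sigma=(1+s)/2<1$.

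For $v_1+v_2$, let $Q$ consist of all $u\in H^1$ for which $\|u\|_Q^2=\|u\|_{H^1}^2+\int\bar u\cdot v_2u\,dx$ is finite. This is a Hilbert space and \eqref{adm} holds. The bounded functions $u\min(1,N/|u|)$ tend to $u$ in $Q$ as $N\to\infty$. Cut-off and mollification approximate a bounded function in $Q$, by dominated convergence. So $C_c^\infty$ is dense.
\end{proof}

Until the end of section \ref{secpf}, $v$ is admissible. For $u\in Q$ and smooth $\chi$ put
\[
\|u\|_t^2=\|u\|_Q^2+t^2\|u\|_{L^2}^2,\qquad [\chi]_t=\|\chi\|_{L^\infty}+t^{-1}\|\nabla\chi\|_{L^\infty}.
\]

\begin{lem}\label{lemmod}
\emph{(i)} If $\chi$ is smooth and scalar and $t\ge1$, then $\|\chi u\|_t\le C[\chi]_t\|u\|_t$.

\emph{(ii)} If $w\in H^1(\R^2,\C^n)$ vanishes in $D$, then $w\in Q$, $\|w\|_Q\le C\|w\|_{H^1}$ and $V(w,\cdot)=V(\cdot,w)=0$.
\end{lem}

\begin{proof}
(i) We may assume that $u\in C_c^\infty$, $\chi$ is real and $[\chi]_t=1/2$. With $\chi'=(1-\chi^2)^{1/2}$ we have
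\[
\B(\chi u,\chi u)+\B(\chi'u,\chi'u)=\B(u,u)+\int(|\nabla\chi|^2+|\nabla\chi'|^2)|u|^2dx.
\]
Now take real parts and apply \eqref{adm}.

(ii) Since $\partial D$ is Lipschitz, $w$ is an $H^1$ limit of test functions supported in $\R^2\setminus\bar D$. The form $V$ vanishes on these, and their $Q$ and $H^1$ norms are equivalent by \eqref{adm}.
\end{proof}

Let $Q_\loc$ be the space of all $u$ such that $\chi u\in Q$ for every $\chi\in C_c^\infty$. It contains the smooth functions, and $Q_\loc\cap H^1=Q$ by Lemma \ref{lemmod}. As $v$ has compact support, $V$ extends to $Q_\loc$, and $V(\chi u,w)=V(u,\bar\chi w)$. Let $Q^*$ be the space of distributions $F$ with $|\langle F,\bar w\rangle|\le C\|w\|_Q$. For $u\in Q_\loc$ the product $vu\in Q^*$ is defined by $\langle vu,\bar w\rangle=V(u,w)$. It is supported in $\bar D$ and depends only on $u|_D$.

Since $Q_0$ embeds compactly in $L^2$, the existence of $u_f$ follows from \eqref{adm}, \eqref{direig} and the Fredholm alternative. By Lemma \ref{lemmod}(ii), a function in $Q$ with zero trace is the sum of an element of $Q_0$ and a function vanishing in $D$. Hence $u_f|_D$ is unique and \eqref{defphi} is well defined. We give $T$ the quotient norm and take $u_f$ outside $D$ to be the image of $f$ under a fixed bounded extension operator $H^{1/2}\to H^1$. Then $\|u_f\|_Q$ is comparable to $\|f\|_T$.

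\begin{lem}\label{lemT}
Under \eqref{direig}, the values of $\langle\Phi f,g\rangle$ on traces of smooth functions determine the space $T$ and the map $\Phi$ on $T$.
\end{lem}

\begin{proof}
By \eqref{adm},
\[
\|f\|_T^2\le C\big(|\langle\Phi f,\bar f\rangle|+\|f\|^2_{H^{1/2}}+\|u_f\|^2_{L^2(D)}\big).
\]
The map $f\mapsto u_f|_D$ is compact from the Hilbert space $T$ to $L^2(D)$, and $T$ embeds in $H^{1/2}$. So $\|u_f\|_{L^2(D)}\le\eta\|f\|_T+C_\eta\|f\|_{H^{1/2}}$ for every $\eta>0$. It follows that $\|f\|_T^2$ is comparable to $|\langle\Phi f,\bar f\rangle|+\|f\|^2_{H^{1/2}}$. Finally, traces of smooth functions are dense in $T$.
\end{proof}

\section{Preliminaries}\label{secpre}

In this section we construct and estimate the solutions $\psi_\pm$, and prove an identity for their products. Let $e_1,\dots,e_n$ be the standard basis of $\C^n$, regarded as constant functions, and put
\begin{gather}
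\eps(t)=\max_j\sup_{\|w\|_t\le1}\big(|V(e_j,w)|+|V(w,e_j)|\big),\qquad t\ge0,\\
\label{defom}
\omega(R)=\frac1R\Big(1+\int_0^R\eps(t)^2dt\Big).
\end{gather}
The function $\eps$ is bounded and nonincreasing, so $\eps(R)^2\le\omega(R)$. If $t_l\to\infty$ and $\|w_l\|_{t_l}\le1$, then $w_l$ is bounded in $Q$ and tends to zero in $L^2$, so it tends weakly to zero in $Q$. Hence $\eps(t)\to0$ and $\omega(R)\to0$. If $\|v\|_{H^{-s}}\le N$, $1/2<s<1$, the inequality $\|w\|_{H^s}\le\|w\|_{H^1}^s\|w\|_{L^2}^{1-s}$ gives
\begin{equation}\label{omHs}
\eps(t)\le CN(1+t)^{s-1},\qquad\omega(R)\le C(1+N^2)R^{-2(1-s)},\quad R\ge1.
\end{equation}

The constants $c,C,\rho$ below depend only on $D$, $\Omega$, $n$, the space $Q$, the constants $c_0,C_0$, and a majorant of $\eps$ tending to zero. In particular they are uniform on bounded subsets of $H^{-s}$.

\begin{lem}\label{lemlow}
Let $t\ge1$ and $w\in Q$. Let $b:\R^2\to\C^n$ and $\phi:\R^2\to\C$ be smooth, with finite $C^1$ norms. Then
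\begin{align}
\label{low1}
|V(b,w)|+|V(w,b)|&\le C\eps(t)[b]_t\|w\|_t,\\
\label{low2}
\|\widehat{\phi v}\|_{L^2(|\xi|\le t)}&\le Ct\,\eps(t)\|\phi\|_{C^1}.
\end{align}
\end{lem}

\begin{proof}
We have $V(b,w)=\sum_jV(e_j,\bar b_jw)$ and $V(w,b)=\sum_jV(\bar b_jw,e_j)$. So \eqref{low1} follows from Lemma \ref{lemmod}(i).

Let $F\in L^2(\R^2,\C^n)$ have spectrum in $\{|\xi|\le t\}$. Then $F\in Q_\loc\cap H^1=Q$, and $[F]_t\le Ct\|F\|_{L^2}$ by Bernstein's inequality. By \eqref{adm} and \eqref{low1},
\[
\|F\|_t^2\le Ct^2\|F\|_{L^2}^2+Ct\|F\|_{L^2}\|F\|_t,
\]
so $\|F\|_t\le Ct\|F\|_{L^2}$. Therefore $|V(e_j,\bar\phi F)|\le Ct\,\eps(t)\|\phi\|_{C^1}\|F\|_{L^2}$, and \eqref{low2} follows by duality.
\end{proof}

From now on $t=|k|\ge1$. Fix $\Lambda\ge2$ such that $4\Lambda^{-2}\|\nabla u\|_{L^2}^2\le c_0\|u\|_Q^2$ on $Q$. Let $X_k$ be the Hilbert space of $\C^n$-valued functions $b$ whose Fourier transform is a function supported in $\{|\xi|\le\Lambda t\}$, with
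\[
\|b\|_{X_k}^2=\int|p_k||\hat b|^2d\xi<\infty.
\]
Norms of this type, and their averaging in $k$, are due to Haberman and Tataru \cite{HT}. We use them only for $|\xi|\le\Lambda t$; the higher frequencies will be controlled by \eqref{adm}. For compactly supported $F\in Q^*$ put
\[
\|F\|_{t,*}=\sup_{\|w\|_t\le1}|\langle F,\bar w\rangle|,\qquad
\|F\|_{X_k^*}^2=\int_{|\xi|\le\Lambda t}\frac{|\hat F|^2}{|p_k|}\,d\xi.
\]
Up to a constant factor, the second norm is dual to that of $X_k$.

\begin{lem}\label{lemX}
For $b,b'\in X_k$ and $w\in Q$ we have
\begin{align}
\label{X1}
[b]_t+t^{1/2}\|b\|_{L^4}+t^{-1/2}\|\nabla b\|_{L^4}&\le C\|b\|_{X_k},\\
\label{X2}
|V(b,w)|+|V(w,b)|&\le C\eps(t)\|b\|_{X_k}\|w\|_t,\\
\label{X3}
|V(b,b')|&\le C\eps(t)\|b\|_{X_k}\|b'\|_{X_k}.
\end{align}
\end{lem}

\begin{proof}
Since $|p_k(\xi)|=|\xi-i\bar k||\xi+i\bar k|$, the integral of $1/|p_k|$ over $\{|\xi|\le\Lambda t\}$ is finite and independent of $k$. Thus $\|\hat b\|_{L^1}\le C\|b\|_{X_k}$, so $b$ is smooth and $[b]_t\le C\|b\|_{X_k}$.

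On the half-plane of points nearer to $\pm i\bar k$ than to $\mp i\bar k$ we have $|p_k|\ge t|\xi\mp i\bar k|$. Split $\hat b$ between these half-planes, translate each part, and use the embedding $\dot H^{1/2}(\R^2)\subset L^4(\R^2)$. This gives $\|b\|_{L^4}\le Ct^{-1/2}\|b\|_{X_k}$. The same bound applied to $\nabla b$ completes the proof of \eqref{X1}, and \eqref{X2} then follows from \eqref{low1}.

The products $b_j\bar b_i'$ have spectrum in $\{|\xi|\le2\Lambda t\}$ and $L^2$ norm at most $Ct^{-1}\|b\|_{X_k}\|b'\|_{X_k}$. So \eqref{X3} follows from \eqref{low2} with $\phi=1$.
\end{proof}

\begin{lem}\label{lemsolv}
There is $\rho\ge1$ such that, for $|k|\ge\rho$ and every $f\in Q^*$ supported in $\bar\Omega$, the equation
\begin{equation}\label{equ}
u=g_k*(f-vu)
\end{equation}
has exactly one solution $u\in Q_\loc$. Moreover $u=h+b$, with $h\in Q$, $b\in X_k$ and
\begin{equation}\label{estu}
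\|h\|_t+\|b\|_{X_k}\le C\big(\|f\|_{t,*}+\|f\|_{X_k^*}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\tilde p=p_k+2t^2\mathbf 1_{\{|\xi|\le\Lambda t\}}$, so that $\Ree\tilde p\ge\frac12(|\xi|^2+t^2)$. Let $\tilde P$ and $S$ be the Fourier multipliers with symbols $\tilde p$ and $1/p_k-1/\tilde p$. The latter symbol is supported in $\{|\xi|\le\Lambda t\}$ and bounded by $4/|p_k|$. Thus $\|SF\|_{X_k}\le4\|F\|_{X_k^*}$.

We claim that \eqref{equ} is equivalent, through $u=h+b$, to the system
\begin{equation}\label{syst}
(\tilde P+v)h+vb=f,\qquad b+S(vh+vb)=Sf,\qquad (h,b)\in Q\times X_k.
\end{equation}
Put $F=f-vu$. If $(h,b)$ solves \eqref{syst}, then $h=\tilde P^{-1}F$ and $b=SF$, so $u=g_k*F$. Conversely, let $u\in Q_\loc$ solve \eqref{equ}. Then $F$ has compact support and is obtained from $u\in H^1_\loc$ by a second order operator with constant coefficients, so $F\in H^{-1}$. Hence $b=SF\in X_k$ and $h=\tilde P^{-1}F=u-b\in H^1\cap Q_\loc=Q$, and \eqref{syst} holds.

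By \eqref{adm}, \eqref{defp} and the choice of $\Lambda$, for large $t$,
\[
\Ree\langle(\tilde P+v)h,\bar h\rangle\ge\Ree\B(h,h)+t^2\|h\|_{L^2}^2-2\Lambda^{-2}\|\nabla h\|_{L^2}^2\ge c\|h\|_t^2.
\]
By the Lax-Milgram lemma, $\tilde P+v:Q\to Q^*$ is invertible, and the inverse is bounded from $\|\cdot\|_{t,*}$ to $\|\cdot\|_t$ uniformly in $k$. By \eqref{X2} and \eqref{X3}, the other terms in \eqref{syst} satisfy
\[
\|vb\|_{t,*}+\|S(vh+vb)\|_{X_k}\le C\eps(t)\big(\|h\|_t+\|b\|_{X_k}\big).
\]
Since $\eps(t)\to0$, a Neumann series gives unique solvability and \eqref{estu} for large $t$.
\end{proof}

Conjugating by $e^{\Ree(kz)}$, we see that $U=G_k*(f-vU)$ has a unique solution $U=\Res_kf$ in $Q_\loc$. For each fixed $\chi\in C_c^\infty$,
\begin{equation}\label{estR}
\|\chi\Res_kf\|_Q\le e^{C|k|}\|f\|_{Q^*},
\end{equation}
with $C$ depending also on $\chi$. Indeed, by Lemma \ref{lemmod}(i), the $Q^*$ norm of $e^{-\Ree(kz)}f$ and its Fourier transform on $\{|\xi|\le\Lambda t\}$ are bounded by $e^{Ct}\|f\|_{Q^*}$; then one applies \eqref{estu}, \eqref{X1} and Lemma \ref{lemmod}(i) again.

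For smooth $H$, the function $\mathcal S_kH=H-\Res_k(vH)$ is the unique solution of $U=H-G_k*(vU)$, and $\mathcal S_k:C^\infty\to Q_\loc$ is continuous. In particular \eqref{defpsi} has the unique solution $\psi_\pm=\mathcal S_k(E_\pm I)$. It satisfies $(-\Delta+v)\psi_\pm=0$ in $\mathcal D'(\R^2)$, and hence, by density, against all test functions in $Q_0$.

The transposed potential $v^T$ has the form $V(\bar w,\bar u)$. So it is admissible, with the complex conjugate space $\bar Q$, the same constants and the same function $\eps$. We denote by $\tilde\psi_\pm(z,k)$ the transposes of the Faddeev solutions of $v^T$ at $-k$; they satisfy $\Delta\tilde\psi_\pm=\tilde\psi_\pm v$. Write
\[
\psi_\pm=E_\pm(I+r_\pm),\qquad\tilde\psi_\pm=E_\pm^{-1}(I+\tilde r_\pm).
\]

\begin{lem}\label{lemavg}
For $R\ge\rho$ and $\phi\in C_c^\infty(\Omega)$ we have
\begin{align}
\label{avg1}
\M\big(R\|r_\pm\|_{L^2(\Omega)}^2+R^{-1}\|\nabla r_\pm\|_{L^2(\Omega)}^2\big)&\le C\omega(R),\\
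\label{avg2}
\M|\langle vr_\pm,\phi\rangle|&\le C\omega(R)\|\phi\|_{C^1}.
\end{align}
The same estimates hold for $\tilde r_\pm$ and $\tilde r_\pm v$.
\end{lem}

\begin{proof}
Let $\sigma_\pm=e^{\pm i\Imm(kz)}$; multiplication by $\sigma_\pm$ translates Fourier transforms by $\pm i\bar k$. For $\phi$ as above, or $\phi=1$, put
\[
N_k(\phi)=\eps(t)\|\phi\|_{C^1}+\|\sigma_+\phi v\|_{X_k^*}+\|\sigma_-\phi v\|_{X_k^*}.
\]
The columns of $\sigma_\pm r_\pm$ solve \eqref{equ} with $f=-\sigma_\pm ve_j$. By \eqref{low1} and \eqref{estu}, $\sigma_\pm r_\pm=h+b$ with $\|h\|_t+\|b\|_{X_k}\le CN_k(1)$. So \eqref{X1} gives
\[
t^{1/2}\|r_\pm\|_{L^2(\Omega)}+t^{-1/2}\|\nabla r_\pm\|_{L^2(\Omega)}\le CN_k(1).
\]
Using \eqref{low1} for $h$, and duality and $|p_k(-\xi)|=|p_k(\xi)|$ for $b$, we also get
\[
|\langle vr_\pm,\phi\rangle|=|\langle v(h+b),\sigma_\mp\phi\rangle|\le CN_k(\phi)N_k(1).
\]
It remains to show that $\M N_k(\phi)^2\le C\omega(R)\|\phi\|_{C^1}^2$. We have $\eps(t)^2\le\omega(R)$, and $\M(|\eta\pm2i\bar k|^{-1})\le C/R$ for all $\eta$. Thus
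\[
\M\|\sigma_\pm\phi v\|_{X_k^*}^2\le\M\int_{|\eta|\le4\Lambda R}\frac{|\widehat{\phi v}(\eta)|^2\,d\eta}{|\eta||\eta\pm2i\bar k|}\le\frac CR\int_{|\eta|\le4\Lambda R}\frac{|\widehat{\phi v}(\eta)|^2}{|\eta|}\,d\eta.
\]
For $|\eta|\le1$ we have $|\widehat{\phi v}(\eta)|\le C\|\phi\|_{C^1}$ by \eqref{low1}. On the dyadic annuli $2^{j-1}<|\eta|\le2^j$ we use \eqref{low2}. Since $\eps$ is nonincreasing, the last integral is at most
\[
C\|\phi\|_{C^1}^2\Big(1+\sum_{2\le2^j\le8\Lambda R}2^j\eps(2^j)^2\Big)\le C\|\phi\|_{C^1}^2R\,\omega(R).
\]
The estimates for $\tilde r_\pm$ are those for $v^T$.
\end{proof}

The next identity is the basis of the reconstruction. It is an analogue of the bilinear identity for wave functions in soliton theory \cite{DJKM}. We derive it from the classical formula for the $k$-derivative of the Faddeev Green function (cf.\ \cite[Lemma 2.5]{Na}).

\begin{lem}\label{lembil}
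The functions $\psi_\pm$ depend continuously on $k$, $|k|\ge\rho$, in $Q_\loc$. For $t\ge\rho$ and almost all $(\zeta,z)\in\Omega\times\Omega$,
\begin{equation}\label{bil}
\int_0^{2\pi}\big(\psi_+(\zeta,k)\tilde\psi_+(z,k)-\psi_-(\zeta,k)\tilde\psi_-(z,k)\big)\,d\theta=0,\qquad k=te^{i\theta}.
\end{equation}
\end{lem}

\begin{proof}
The Fourier transform of $1/(\pi z)$ is $2/(i\xi)$. So \eqref{defp} and \eqref{defG} give
\[
\partial G_k=-\frac{E_+}{4\pi z},\qquad\bar\partial G_k=-\frac{E_-}{4\pi\bar z},\qquad G_k(z)=G_1(kz).
\]
Consequently
\begin{equation}\label{dG}
\frac{\partial G_k}{\partial\theta}=\frac{E_+-E_-}{4\pi i},\qquad t\frac{\partial G_k}{\partial t}=-\frac{E_++E_-}{4\pi},
\end{equation}
and $G_{k'}-G_k$ is smooth in $(z,k')$. Let $f\in Q^*$ be supported in $\bar\Omega$, and put $U_k=\Res_kf$, $F_k=f-vU_k$. Subtracting the equations $U_k=G_k*F_k$ for two values of $k$, we find
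\begin{equation}\label{resid}
U_{k'}-U_k=\mathcal S_k\big((G_{k'}-G_k)*F_{k'}\big).
\end{equation}
By \eqref{estR}, $F_{k'}$ stays bounded in $Q^*$ as $k'\to k$. Hence $U_k$ is continuous in $k$, and so are $F_k$ and $\psi_\pm=E_\pm I-\Res_k(vE_\pm)$. Since $E_\pm*F_k=E_\pm\langle F_k,E_\pm^{-1}\rangle$, difference quotients in \eqref{resid} now give
\begin{equation}\label{dU}
4\pi i\,\frac{\partial U_k}{\partial\theta}=\psi_+\langle F_k,E_+^{-1}\rangle-\psi_-\langle F_k,E_-^{-1}\rangle.
\end{equation}

Take $f\in C_c^\infty(\Omega,\C^n)$, and let $y$ be the transpose of the $j$-th row of $\tilde\psi_\pm$. Then $\bar y\in Q_\loc$ and $E_\pm^{-1}e_j=y+G_{-k}*(v^Ty)$. Both $F_k=-\Delta U_k$ and $v^Ty=\Delta y$ are compactly supported elements of $H^{-1}$. Convolution with $G_k$ maps such elements continuously to $H^1_\loc$, and its transpose is convolution with $G_{-k}$. Therefore
\begin{align*}
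\langle F_k,E_\pm^{-1}e_j\rangle&=\langle F_k,y\rangle+\langle v^Ty,U_k\rangle\\
&=\langle f,y\rangle-V(U_k,\bar y)+V(U_k,\bar y)=\langle f,y\rangle,
\end{align*}
where the second equality follows by approximating $\bar y$ and $U_k$ in $Q_\loc$ by smooth functions. Thus $\langle F_k,E_\pm^{-1}\rangle=\int\tilde\psi_\pm f\,dx$. The integral of \eqref{dU} over $0\le\theta\le2\pi$ vanishes, and $f$ is arbitrary, so \eqref{bil} follows.
\end{proof}

\section{Proofs of Theorem \ref{theorec}, Proposition \ref{propsolv} \\ and Corollaries \ref{coruni}, \ref{corstab}}\label{secpf}

For $f\in T$ let $u_f^0$ be the harmonic function in $D$ with trace $f$. Let $w_f\in H^1(\R^2)$ be equal to $u_f-u_f^0$ in $D$ and to zero elsewhere. By \eqref{defphi}, $-\Delta w_f+vu_f=(\Phi-\Phi_0)f$ in $\mathcal D'(\R^2)$. Hence
\begin{equation}\label{layer}
G_k*\big((\Phi-\Phi_0)f\big)=w_f+G_k*(vu_f).
\end{equation}

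\begin{proof}[Proof of Proposition \ref{propsolv} and of \eqref{bord}]
Equation \eqref{defpsi} was solved in section \ref{secpre}. Let $f=\psi_\pm|_{\partial D}$. Then $\psi_\pm=u_f$ in $D$, so by \eqref{layer} the right side of \eqref{bord} equals $\psi_\pm-w_f$. This proves \eqref{bord}.

Conversely, let $f$ solve \eqref{bord} on $\partial D$ and put $U=E_\pm I-G_k*((\Phi-\Phi_0)f)$. This function is harmonic in $D$ with trace $f$, so $U+w_f=u_f$ in $D$. By Lemma \ref{lemmod}(ii), $U+w_f\in Q_\loc$, and by \eqref{layer} it solves \eqref{defpsi}. Thus $U+w_f=\psi_\pm$ and $f=\psi_\pm|_{\partial D}$.

If $V$ is compact on $H^1$, then $Q=H^1$, and \eqref{defphi} gives Alessandrini's identity $\langle(\Phi-\Phi_0)f,\bar g\rangle=V(u_f,u_g^0)$ (cf.\ \cite{A}). So $\Phi-\Phi_0:H^{1/2}\to H^{-1/2}$ is compact. The single layer operator with kernel $G_k$ is bounded from $H^{-1/2}$ to $H^{1/2}$, and the last assertion follows.
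\end{proof}

We need three more lemmata. Call $m\in\mathcal H_R$ \emph{compatible at $z$} if
\begin{equation}\label{comp}
\M\big(m_+(k)\,(E_+\partial\tilde\psi_+)(z,k)-m_-(k)\,(E_-\partial\tilde\psi_-)(z,k)\big)=0.
\end{equation}
For almost every $z\in\Omega$ the functions $\partial\tilde\psi_\pm(z,\cdot)$ are square integrable on the annulus, and then \eqref{comp} defines a closed subspace of $\mathcal H_R$.

\begin{lem}\label{lemcomp}
Let $R\ge\rho$. For almost every $z\in D$, all elements of $\overline{\operatorname{ran}K_z}$ are compatible at $z$. For $z\in\Omega\setminus\bar D$, the pair $(E_\pm^{-1}\psi_\pm)(z,\cdot)$ is compatible at $z$.
\end{lem}

\begin{proof}
All factors in \eqref{bil} are continuous in $k$ with values in $H^1(\Omega)$. So we may differentiate in $z$, take the trace in $\zeta$ and integrate in $t$. This gives
\[
\M\big(\psi_+(\zeta,k)\partial\tilde\psi_+(z,k)-\psi_-(\zeta,k)\partial\tilde\psi_-(z,k)\big)=0
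\]
for almost all $(\zeta,z)\in\partial D\times\Omega$. Multiplying on the left by $\ell(\zeta)$ and integrating over $\partial D$, we obtain the first claim. Outside $\bar D$ all factors are harmonic. So the same identity holds for all $\zeta,z\in\Omega\setminus\bar D$, and we may take $\zeta=z$.
\end{proof}

\begin{lem}\label{lemran}
Let $R\ge\rho$ and let $v'$ be an admissible potential satisfying \eqref{direig}, with space $Q'$. Let $\Psi_\pm(\cdot,k)$, $R\le|k|\le2R$, be continuous in $k$ with columns in $Q'_\loc$, and solve \eqref{equa} with potential $v'$ and boundary values $\psi_\pm(\cdot,k)|_{\partial D}$. Then $(E_\pm^{-1}\Psi_\pm)(z,\cdot)\in\overline{\operatorname{ran}K_z}$ for almost every $z\in D$. In particular this holds for $\Psi_\pm=\psi_\pm$.
\end{lem}

\begin{proof}
Since $E_\pm(0,k)=1$, we must show that $(\Psi_+,\Psi_-)(z,\cdot)\in\overline{\operatorname{ran}K_0}$. Let $(c_+,c_-)\in\mathcal H_R$ be orthogonal to $\operatorname{ran}K_0$, and put $U=\M(\Psi_+c_+^*+\Psi_-c_-^*)$. Orthogonality means that $\int_{\partial D}\operatorname{tr}(\ell U)\,|d\zeta|=0$ for all $\ell$, that is, $U|_{\partial D}=0$. The columns of $U$ solve \eqref{equa} with potential $v'$, so $U=0$ in $D$ by \eqref{direig}. Hence, for almost every $z\in D$, the scalar product $\operatorname{tr}U(z)$ of $(\Psi_+,\Psi_-)(z,\cdot)$ and $(c_+,c_-)$ vanishes. It suffices to apply this to a countable dense subset of $(\operatorname{ran}K_0)^\perp$.
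\end{proof}

\begin{lem}\label{lemkey}
Let $R\ge\rho$ and let $m\in L^2(\Omega,\mathcal H_R)$ be such that $m(z,\cdot)$ is compatible at $z$ for almost every $z$. Put $\beta=\|m-(I,I)\|_{L^2(\Omega,\mathcal H_R)}$. Then, for $\phi\in C_c^\infty(\Omega)$,
\[
\big|\langle4\bar\partial\,\M(km_+)-v,\phi\rangle\big|\le C\big(\omega(R)+(R\,\omega(R))^{1/2}\beta\big)\|\phi\|_{C^2}.
\]
\end{lem}

\begin{proof}
Put $A_+=(\partial-k)\tilde r_+$ and $A_-=\partial\tilde r_-$. Then
\[
E_+\partial\tilde\psi_+=-kI+A_+,\qquad E_-\partial\tilde\psi_-=A_-.
\]
So \eqref{comp} reads
\[
\M(km_+)=\M(A_+-A_-)+J,\qquad J=\M\big((m_+-I)A_+-(m_--I)A_-\big).
\]
Since $E_+$ is holomorphic and $4\bar\partial\partial\tilde\psi_+=\tilde\psi_+v$, we have $4\bar\partial A_+=v+\tilde r_+v$. Also $4\bar\partial A_-=\Delta\tilde r_-$. Therefore
\[
\langle4\bar\partial\,\M(km_+)-v,\phi\rangle=\M\langle\tilde r_+v,\phi\rangle-\M\langle\tilde r_-,\Delta\phi\rangle-4\langle J,\bar\partial\phi\rangle.
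\]
By \eqref{avg2} the first term is at most $C\omega(R)\|\phi\|_{C^1}$. By \eqref{avg1} the second is at most $C(\omega(R)/R)^{1/2}\|\phi\|_{C^2}$, and $1/R\le\omega(R)$. Finally, \eqref{avg1} gives $\M\|A_\pm\|_{L^2(\Omega)}^2\le CR\,\omega(R)$, so $\|J\|_{L^1(\Omega)}\le C(R\,\omega(R))^{1/2}\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorec}]
Formula \eqref{bord} has been proved. The function $m^R$ is measurable, because \eqref{defm} is a pointwise limit of continuous functions of $z$. By Lemma \ref{lemcomp} it is compatible at almost every $z\in\Omega$.

For almost every $z\in D$, the pair $(I+r_+,I+r_-)(z,\cdot)$ lies in $\overline{\operatorname{ran}K_z}$ by Lemma \ref{lemran}, while $m^R(z,\cdot)$ is the point of this subspace nearest to $(I,I)$. Hence
\[
\|m^R(z,\cdot)-(I,I)\|\le\|(r_+,r_-)(z,\cdot)\|,
\]
and outside $\bar D$ there is equality by definition. By \eqref{avg1}, Lemma \ref{lemkey} applies to $m^R$ with $\beta\le C(\omega(R)/R)^{1/2}$. This gives \eqref{estv} and \eqref{recv}. The last assertion is \eqref{omHs}.
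\end{proof}

\begin{proof}[Proof of Corollary \ref{coruni}]
By Lemma \ref{lemT} the two potentials have the same space $T$, and $\Phi_1=\Phi_2$ on it. By Proposition \ref{propsolv} and \eqref{bord}, their Faddeev solutions agree on $\partial D$ and in $\C\setminus\bar D$ for large $|k|$. So the distributions $v_R$ agree for large $R$, and $v_1=v_2$ by \eqref{recv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corstab}]
Here $Q=H^1$, and by Lemma \ref{lemex} and \eqref{omHs} the constants depend only on $D,\Omega,n,s,N$. Superscripts $1,2$ refer to the two potentials. Let $R\ge\rho$, $R\le|k|\le2R$ and $f=\psi_\pm^2|_{\partial D}$. Let $\Psi_\pm$ be equal to $\psi^2_\pm$ outside $D$ and to $u_f^1$ in $D$, so that $\Psi_\pm=\psi_\pm^2-w_f^2+w_f^1$. By \eqref{defpsi} and \eqref{layer},
\[
\Psi_\pm=E_\pm I+G_k*\big((\Phi_1-\Phi_2)f-v_1\Psi_\pm\big).
\]
Thus $\Psi_\pm-\psi_\pm^1=\Res_k^1((\Phi_1-\Phi_2)f)$. By \eqref{estR} we have $\|f\|_{H^{1/2}}\le e^{CR}$, and then
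\begin{equation}\label{close}
\|E_\pm^{-1}(\Psi_\pm-\psi^1_\pm)\|_{L^2(\Omega)}\le e^{CR}d.
\end{equation}
By Lemmata \ref{lemcomp} and \ref{lemran}, at almost every $z\in\Omega$ the pair $E_\pm^{-1}\psi_\pm^1$ is compatible for $v_1$, and the pair $E_\pm^{-1}\Psi_\pm$ is compatible for $v_2$. Apply Lemma \ref{lemkey} to both and subtract. Using \eqref{avg1} for $v_1$, \eqref{close} and \eqref{omHs}, we get
\[
|\langle v_1-v_2,\phi\rangle|\le C\big(R^{-2(1-s)}+e^{C_1R}d\big)\|\phi\|_{C^2}.
\]
For small $d$ choose $R=(2C_1)^{-1}\log(1/d)$. For the remaining $d$ the estimate follows from $\|v_j\|_{H^{-s}}\le N$.
\end{proof}

\section{Proof of Theorem \ref{theocex}}\label{seccex}

We surround $D_0$ by infinitely many rings of small discs. In each disc we place a well which forces every solution to have mean zero on the boundary of the disc. These constraints make solutions decay geometrically from one ring to the next.

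\subsection*{The potential}
The hypothesis on $\Theta$ is preserved when $\Theta(t)$ is replaced by $\Theta(ct)$. So after a translation and a dilation we may assume that $D_0=\{|z|<1\}$. Let $R_j=1+1/j$ and $d_j=R_j-R_{j+1}$, and fix $j_0\ge2$ with $\{|z|\le R_{j_0}\}\subset D$.

For $j\ge j_0$ divide the ring $S_j=\{R_{j+1}<|z|<R_j\}$ by rays into $j^2$ congruent cells. At the middle of each cell place a disc $B$ of radius $r_j=d_j/8$. The concentric disc $2B$ of radius $2r_j$ lies in the cell. Let $\eta_j\in C_c^\infty(\{|z|<R_j\})$ be real, equal to $1$ for $|z|\le R_j-d_j/4$, with $|\nabla\eta_j|\le C/d_j$. Each $\eta_j$ is constant on each of the discs $2B$.

Let $L_j\ge4$ and $\delta_j=r_je^{-L_j}$. For a disc $B\subset S_j$, let $r$ be the distance to its centre and put
\[
\gamma_B=\begin{cases}\log(r_j/r),&r\ge\delta_j,\\ L_j+\frac12(1-r^2/\delta_j^2),&r<\delta_j.\end{cases}
\]
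Define $v=-2/(\delta_j^2\gamma_B)$ on the set $\{r<\delta_j\}$, for each $B$, and $v=0$ elsewhere. Then $\gamma_B\in C^1$, $\gamma_B=0$ on $\partial B$, and $\Delta\gamma_B=v\gamma_B$ in $2B$. Moreover $|v|\le t_j:=2/(L_j\delta_j^2)$ in $B$, and
\begin{equation}\label{gam}
\int_B\big(|\gamma_B|+|\nabla\gamma_B|+|v\gamma_B|\big)dx\le C,\qquad\int_B\big(|\nabla\gamma_B|^2+|v|\gamma_B^2\big)dx\le CL_j.
\end{equation}
The constants in this section do not depend on $j$ or on the $L_j$. We have
\[
\int_B|v|\,dx\le\frac{2\pi}{L_j},\qquad\int_B\Theta(|v|)\,dx\le\frac{2\pi}{L_j}\,\frac{\Theta(t_j)}{t_j}.
\]
For fixed $j$, the number $t_j$ tends continuously to infinity with $L_j$, and $\log t_j\le3L_j$ for large $L_j$. By the hypothesis on $\Theta$ we can choose $L_j$ so that both integrals are at most $j^{-4}$. There are $j^2$ discs in $S_j$, so $\int_D(|v|+\Theta(|v|))\,dx<\infty$.

For the second part of the theorem we take instead $L_j=e^{\sqrt j}$. Then $\log t_j\le CL_j$, and for $0\le\alpha<1$,
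\[
\int_D|v|\log^\alpha(e+|v|)\,dx\le C\sum_jj^2L_j^{\alpha-1}<\infty.
\]

\subsection*{A coercive auxiliary problem}
For a function $w$ on $2B$, let $w_B$ be its average over rotations about the centre of $B$. Let $Z$ be the closed subspace of all $w\in H^1(D)$ such that $w_B=0$ in $B$ for every $B$, and let $Z_0=Z\cap H_0^1(D)$. Put
\[
a(u,w)=\int_D(\nabla u\cdot\nabla\bar w+vu\bar w)\,dx.
\]
Suppose that $w\in H^1(S_j)$ and $w_B=0$ in each $B\subset S_j$. Since $|v|\le2/(L_jr^2)$ in $B$, Wirtinger's inequality on circles gives
\begin{equation}\label{wirt}
\int_B|v||w|^2dx\le\frac2{L_j}\int_B\frac{|w|^2}{r^2}\,dx\le\frac12\int_B|\nabla w|^2dx.
\end{equation}
After dilation by $1/d_j$ the cells are uniformly bi-Lipschitz images of a square, and $w$ has mean zero on a disc occupying a fixed fraction of each cell. So Poincar\'e's inequality gives
\begin{equation}\label{poin}
\int_{S_j}|w|^2dx\le Cd_j^2\int_{S_j}|\nabla w|^2dx.
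\end{equation}
By \eqref{wirt}, the form $a$ is bounded on $Z$, and $a(w,w)\ge\frac12\|\nabla w\|_{L^2}^2$ there. Since $v$ and $\gamma_B$ are radial in $B$,
\begin{equation}\label{orth}
a(\mathbf 1_B\gamma_B,w)=0,\qquad w\in Z.
\end{equation}

\subsection*{Existence}
Each $f\in H^{1/2}(\partial D)$ has an $H^1$ extension vanishing for $|z|\le R_{j_0}$, and this extension lies in $Z$. By the Lax-Milgram lemma there is $w\in Z$ with trace $f$ such that $a(w,\cdot)=0$ on $Z_0$. Put $\mathcal E_j=\int_{|z|<R_j}|\nabla w|^2dx$. Testing with $\eta_j^2w\in Z_0$ and using \eqref{poin}, we find
\[
\tfrac12\mathcal E_{j+1}\le a(\eta_jw,\eta_jw)=\int|\nabla\eta_j|^2|w|^2dx\le C(\mathcal E_j-\mathcal E_{j+1}).
\]
Hence $\mathcal E_j\le C_f\kappa^j$ for some $\kappa<1$. In particular $w$ is constant in $D_0$. By \eqref{poin} its means over $S_j$ tend to zero. Its means over circles about the origin depend continuously on the radius, so $w=0$ in $D_0$.

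The function $w$ is harmonic in $2B\setminus\bar B$, and $w_B=0$ in $B$. Thus $w_B=c_B\gamma_B$ in $2B\setminus\bar B$, where
\[
2\pi\log2\,|c_B|^2=\int_{2B}|\nabla w_B|^2dx\le\int_{2B}|\nabla w|^2dx\le C_f\kappa^j,\qquad B\subset S_j.
\]
Define
\[
u=w+\sum_Bc_B\mathbf 1_B\gamma_B.
\]
Then $u=0$ in $D_0$, $u=w$ near $\partial D$, and $u_B=c_B\gamma_B$ in all of $2B$. By \eqref{gam} and \eqref{wirt}, $u\in W^{1,1}(D)$, $vu\in L^1(D)$, and
\begin{equation}\label{tail}
\int_{|z|<R_j}(|\nabla u|+|vu|)\,dx\le C_f\,j^2\kappa^{j/2}.
\end{equation}
If $L_j=e^{\sqrt j}$, then $\sum_j j^2L_j\kappa^j<\infty$, so also $u\in H^1(D)$ and $\int_D|v||u|^2dx<\infty$.

Let $\phi\in C_c^\infty(D\setminus\bar D_0)$; its support meets finitely many of the discs $2B$. Take radial $\chi_B\in C_c^\infty(2B)$ equal to $1$ on $B$. Then $\phi'=\phi-\sum_B\chi_B\phi_B\in Z_0$, so $a(u,\phi')=a(w,\phi')=0$ by \eqref{orth}. Averaging over rotations, we also have $a(u,\chi_B\phi_B)=c_Ba(\gamma_B,\chi_B\phi_B)=0$. Thus $a(u,\phi)=0$.

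For arbitrary $\phi\in C_c^\infty(D)$ it follows that $a(u,\phi)=a(u,\eta_j\phi)$. This tends to zero by \eqref{tail}, since $|\nabla\eta_j|\le Cj^2$. So $u$ is a distributional solution for $v$. As $qu=0$, it is also one for every $v+q$.

\subsection*{Uniqueness}
Let $u$ be a distributional solution for $v+q$ with $f=0$. Since $\Delta u\in L^1(D)$ and $u$ is $H^1$ near $\partial D$, we have $u\in L^2(D)$. The potential is locally bounded in $D\setminus\bar D_0$, so $u$ is $C^1$ there. The function $u_B$ is a radial $C^1$ solution in $2B$. Its Wronskian $r(\gamma_Bu_B'-\gamma_B'u_B)$ is constant and vanishes at $r=0$, so $u_B=c_B\gamma_B$ in $2B$ for some $c_B$.

In $D\setminus\bar D_0$ put $w=u-\sum_Bc_B\mathbf 1_B\gamma_B$, a locally finite sum, and let
\[
\mathcal F_j=\int_{D\cap\{|z|>R_j\}}|\nabla w|^2dx<\infty.
\]
The functions $(1-\eta_j)w$ and $(1-\eta_j)^2w$, extended by zero, belong to $Z_0$. They are supported in $\{|z|>R_{j+1}\}$, where $v$ is bounded and $q=0$, so they may be used as test functions. By \eqref{orth}, $a(w,(1-\eta_j)^2w)=a(u,(1-\eta_j)^2w)=0$. Hence
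\[
\tfrac12\mathcal F_j\le a\big((1-\eta_j)w,(1-\eta_j)w\big)=\int|\nabla\eta_j|^2|w|^2dx.
\]
By \eqref{poin} the right side is at most $C(\mathcal F_{j+1}-\mathcal F_j)$, so $\mathcal F_{j+1}\ge(1+c)\mathcal F_j$ with $c>0$. It is also at most $Cj^4\|u\|_{L^2}^2$, because $w=u$ on the support of $\nabla\eta_j$. These two bounds force $\mathcal F_j=0$ for all $j$, so $w=0$.

In $2B\setminus\bar B$ we now have $u=w=0$, so $c_B=0$ for every $B$. Thus $u$ vanishes outside $D_0$, and $vu=0$. So $u$ solves $-\Delta u+qu=0$ in $D$ and vanishes on an open set. Carleman's unique continuation theorem for bounded potentials \cite{Ca} gives $u=0$. This proves Theorem \ref{theocex}. \qed

\end{document}
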